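\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}

\title[Linear stability of vortex solitons]
{Linear Stability of Vortex Solitons of Every Spin for the
Cubic-Quintic Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

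\begin{document}

\begin{abstract}
We study the matrix Hamiltonian obtained by linearizing the planar
cubic-quintic Schr\"odinger equation about a vortex soliton. In 2002, Pego
and Warchall found numerical evidence that stable vortex solitons exist with
any spin $m$. We prove this. Every nodeless vortex soliton whose frequency is
within $c_0/m^2$ of the limiting value $3/16$ is linearly stable, although it
is a saddle point of the energy at fixed mass, and its linearization has no
embedded eigenvalues. It is also nonlinearly orbitally stable under
perturbations with any nontrivial discrete rotational symmetry. The proof
uses no computer assistance.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The cubic-quintic nonlinear Schr\"odinger equation (NLS) in $\R\times\R^2$,
\begin{equation}\label{e:nls}
 i\psi_t+\Delta\psi+|\psi|^2\psi-|\psi|^4\psi=0,
\end{equation}
is a standard model for media that focus at low intensity and defocus at high
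intensity. Besides its ground states, it has \emph{vortex solitons},
\begin{equation}\label{e:vortex}
 \psi(t,\bx)=e^{i\omega t}e^{im\theta}w(r),\qquad
 w>0,\qquad e^{im\theta}w\in H^1(\R^2).
\end{equation}
Here $(r,\theta)$ are polar coordinates and the integer $m\neq0$ is the
\emph{spin}. Such solutions exist for every $m$ and every $0<\omega<3/16$
\cite{IW,PW}.

To describe the long time dynamics of NLS, one has to know which solitons are
stable. The variational theory \cite{We,GSS} settles this for local
minimizers of the energy at fixed mass. Finer questions, and all questions
about other solitons, lead to the spectrum of a non-self-adjoint matrix
Hamiltonian, and for a long time this spectrum was accessible mainly by
computation. Marzuola and Simpson \cite{MS} gave a numerically assisted proof
that the three dimensional cubic ground state has no embedded eigenvalues, and
they named the cubic-quintic equation as a further case to study. For ground
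states there are now analytic proofs. Collot, Germain and Pacherie \cite{CGP}
treat general nonlinearities on the line, and Kim \cite{Kim} treats all
energy subcritical and critical pure powers.

For vortex solitons, even the absence of exponentially growing modes has
rested on computation. These solitons are saddle points, so that conservation
of energy does not keep the eigenvalues on the imaginary axis. For pure
powers, vortices of large spin are indeed exponentially unstable \cite{Miz}.
However, Quiroga-Teixeiro and Michinel \cite{QM} observed stable vortices of
spin one in simulations of \eqref{e:nls}, and stability for spin two was
reported in \cite{Tow}. Pego and Warchall \cite{PW} reduced the question to
finitely many Evans functions. Their computations indicated that vortices of
\emph{any} spin become spectrally stable as $\omega$ approaches $3/16$. To our
knowledge this prediction had not been proved for any value of $m$. We prove
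it for all of them.

\subsection{Main Results}

We write a perturbation of \eqref{e:vortex} as
$e^{i\omega t}e^{im\theta}(w+\phi_1+i\phi_2)$, and the linearized equation as
$\partial_t\phi=JL\phi$; see Section \ref{s:lin}. Let $\cX$ be the
complexification of the space of $\phi$ with
$e^{im\theta}(\phi_1+i\phi_2)\in H^1(\R^2)$. Phase rotations, changes of
frequency, translations and Galilean boosts account for six dimensions of the
generalized kernel of $JL$, and they cause linear growth in time.

\begin{defn}
A vortex soliton is \emph{linearly stable} if $\cX=\cN\oplus\cU$, where $\cN$
and $\cU$ are closed and invariant under $e^{tJL}$, the space $\cN$ is six
dimensional with $(JL)^2\cN=0$, and
\[
 \sup_{t\in\R}\|e^{tJL}\|_{\cU\to\cU}<\infty .
\]
\end{defn}

Linear stability implies spectral stability, that is,
$\sigma(JL)\subset i\R$. The essential spectrum of $JL$ is
$\{i\mu:\mu\in\R,\ |\mu|\geq\omega\}$.

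\begin{thm}\label{t:main}
There is an absolute constant $c_0>0$ with the following property. Let
$m\neq0$ be an integer and
\begin{equation}\label{e:window}
 \frac3{16}-\frac{c_0}{m^2}<\omega<\frac3{16}.
\end{equation}
Then every vortex soliton \eqref{e:vortex} is linearly stable. Moreover, $JL$
has no eigenvalue $i\mu$ with $\mu\in\R$ and $|\mu|>\omega$.
\end{thm}

The same estimates give nonlinear stability against all perturbations that
keep the vortex at the center by symmetry.

\begin{thm}\label{t:orb}
Assume \eqref{e:window} and let $n\geq2$ be an integer. For each $\nu>0$ there
is $\nu'>0$ such that, if $\psi_0\in H^1(\R^2)$ satisfies
\[
 \psi_0(r,\theta+2\pi/n)=e^{2\pi im/n}\psi_0(r,\theta),\qquad
 \|\psi_0-e^{im\theta}w\|_{H^1}<\nu',
\]
then the solution of \eqref{e:nls} with data $\psi_0$ satisfies
\[
 \sup_{t\in\R}\,\inf_{\gamma\in\R}
 \|\psi(t)-e^{i\gamma}e^{im\theta}w\|_{H^1}<\nu .
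\]
\end{thm}

\begin{rem}
Theorem \ref{t:orb} covers the breakup of the ring into $n$ equal fragments,
and also the symmetric splitting of its core into vortices of lower degree.
Without symmetry we prove only linear stability. The soliton is then a saddle
point of the energy at fixed mass (Remark \ref{r:saddle}), and we make no
claim about its nonlinear stability.
\end{rem}

As in \cite{MS}, we decompose into angular harmonics and prove that a
quadratic form is positive under orthogonality conditions supplied by the
adjoint problem. Our form is a conserved one, and its positivity comes from
explicit Hardy inequalities. The soliton looks like an annular drop of nearly
constant density, with inner radius about $2m^2$ in the units of Section
\ref{s:profile} and a much larger outer radius. Two points need new arguments.

First, the core must not split. Ginzburg--Landau vortices of degree at least
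two do have splitting directions of negative energy \cite{Mir}; see also
\cite{dPLMWY}. We show that here there are none. For small $m$ the core is not
in any asymptotic regime, so this requires inequalities with explicit
constants.

Second, moving the core off center does lower the energy. We compensate by
adding a small multiple of the angular momentum to the energy, in the first
harmonic only.

Factoring out the translation mode is the method used for the degree one
Ginzburg--Landau vortex in \cite{Mir,dPFK}. Adding a second conserved quantity
is the familiar energy-momentum method. Our treatment of embedded eigenvalues
adapts the idea of propagating a sign inward from infinity, used for ground
states in \cite{CGP,Kim}.

\subsection{Organization of Results}

Section \ref{s:profile} states the properties of the profile that we need, and
Section \ref{s:lin} describes the linearized operator. The positivity of the
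bilinear forms is proved in Section \ref{s:forms}. In Section \ref{s:spec} we
deduce Theorems \ref{t:main} and \ref{t:orb}. The estimates on the profile are
proved in Appendix \ref{s:app}.

\section{Properties of the Vortex Profile}\label{s:profile}

By reflection we may assume $m\geq1$. The substitution
$\psi=\frac{\sqrt3}2e^{i\omega t}\Psi(\frac3{16}t,\frac{\sqrt3}4\bx)$ turns
\eqref{e:nls} into
\[
 i\Psi_t+\Delta\Psi=N(|\Psi|^2)\Psi,\qquad
 N(u)=(1-u)(1-3u)-\delta,\qquad \delta=1-\tfrac{16}3\omega .
\]
We work in these variables from now on. The soliton becomes a stationary
solution $e^{im\theta}\rho(r)$, where
\begin{equation}\label{e:ode}
 \rho''+\frac{\rho'}r=\Big(\frac{m^2}{r^2}+N(u)\Big)\rho,\qquad u=\rho^2 .
\end{equation}
It is smooth, $\rho/r^m$ has a positive limit at the origin, and $\rho,\rho'$
decay exponentially. We put
\[
 V=u(1-u)^2,\qquad W=V-\delta u,\qquad D=2uN'(u)=12u^2-8u,
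\]
so that $dW/du=N$ and $D\geq-4/3$. Let $s=\log r$. A dot denotes
$\partial_s=r\partial_r$. The function $\eta=\dot\rho/\rho$ satisfies
\begin{equation}\label{e:ric}
 \dot u=2u\eta,\qquad \dot\eta=m^2+r^2N-\eta^2,\qquad \eta(0+)=m .
\end{equation}

Condition \eqref{e:window} says that
\[
 \eps:=\delta m^2
\]
is smaller than an absolute constant, which we shrink finitely many times. The
letters $c,C$ denote positive absolute constants. In particular, they do not
depend on $m$, $\delta$, the solution $\rho$, or the harmonic under study.

\begin{lem}[Global shape]\label{l:shape}
There are radii $c/\delta\leq R<R_2\leq CR$ such that:
\begin{enumerate}
\item[(a)] $\eta>0$ on $(0,R)$, $\eta<0$ on $(R,\infty)$, and
$1<u(R)\leq1+\delta/2$.
\item[(b)] $u(R_2)=0.95$, $\eta\geq-2r$ for $r\geq R$, and $\eta\leq-cr$ for
$r\geq R_2$.
\end{enumerate}
\end{lem}

In particular $m^2/R\leq C\eps$ and $\int u\,r\,dr\leq CR^2$. Let $R_e<R$ be
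the radius at which $u=1$, and set
\[
 y=r(1-u),\qquad z=\eta^2-y^2 .
\]

\begin{lem}[Slope bounds]\label{l:slope}\mbox{}
\begin{enumerate}
\item[(a)] On $(0,R)$ we have $y<2m^2$ and $\eta<2m^2$, and
$\eta\leq1.9\,m^2$ where $u\geq2/5$. On $(0,R_e)$ we have $z<m^2$.
\item[(b)] On $[40m^2,R_2]$ we have $u\geq0.95$ and $D\geq3.2$. On
$[80m^2,R]$ we have $\eta\leq2m^2/r^2$.
\end{enumerate}
\end{lem}

\begin{lem}[The edge of the core]\label{l:core}
There is $R_1<R_e$, with $R_1\leq Cm^2$, such that $y\leq\sqrt2\,\eta$ on
$(0,R_1]$, with equality at $R_1$, and
\begin{equation}\label{e:edge}
 1-u(R_1)\leq\frac{1+C\eps}{2m^2}.
\end{equation}
On $(0,R_1]$ we also have $\eta\geq c$, we have $z\leq\frac34m^2$ where
$u\geq3/5$, and, if $m\geq2$, we have $z>-2m^2$.
\end{lem}

\section{Linearization about a Vortex Soliton}\label{s:lin}

Inserting $\Psi=e^{im\theta}(\rho+\phi_1+i\phi_2)$ and keeping the linear
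terms gives $\partial_t\phi=JL\phi$, with
\[
 J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
 L=\begin{pmatrix}L_-+D&2mr^{-2}\partial_\theta\\
 -2mr^{-2}\partial_\theta&L_-\end{pmatrix},\qquad
 L_-=-\Delta+\frac{m^2}{r^2}+N .
\]

\subsection{Decomposition into Harmonics}

We have $\cX=\bigoplus_{j\in\mathbb Z}\cX_j$, where $\cX_j$ consists of the
vectors
\[
 \phi=e^{ij\theta}\rho(r)\,\big(F(r),\,iG(r)\big)^T
\]
for which $e^{i(j\pm m)\theta}\rho(F\mp G)\in H^1(\R^2)$. We identify $\phi$
with $v=(F,G)$ and use the inner product $\inner{\cdot}{\cdot}$ of
$L^2(u\,r\,dr)$. Let
\[
 \cD=\partial_r^2+\frac{1+2\eta}r\,\partial_r,\qquad \cL=-\cD+D,\qquad
 \sigma_1(F,G)=(G,F).
\]
On $\cX_j$ the operator $JL$ acts as $i\sigma_1L_j$, where
\begin{equation}\label{e:Lj}
 L_j=\begin{pmatrix}\cL+j^2/r^2&-2mj/r^2\\-2mj/r^2&-\cD+j^2/r^2\end{pmatrix}.
\end{equation}
The flow on $\cX_j$ conserves the two Hermitian forms
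\[
 \cB_j(v,\tilde v)=\inner{L_jv}{\tilde v},\qquad
 \cS(v,\tilde v)=\inner{\sigma_1v}{\tilde v}.
\]
We write $\cB_j[v]=\cB_j(v,v)$ and $\cS[v]=\cS(v,v)$. The map $G\mapsto-G$
exchanges $\cB_j$ with $\cB_{-j}$ and changes the sign of $\cS$.

The coefficients are real, so in proving inequalities we may take $F,G$ real.
Pairs in $C_c^\infty(0,\infty)$, which we call test functions, are dense in
$\cX_j$, because a point has zero capacity in the plane. For test functions,
\begin{align*}
 \cB_j[v]&=\cA[F]+\int u\big(\dot G^2+j^2(F^2+G^2)-4mjFG\big)\,ds,\\
 \cA[F]&=\inner{\cL F}{F}=\int u\big(\dot F^2+r^2DF^2\big)\,ds,\qquad
 \cS[v]=2\int ur^2FG\,ds .
\end{align*}

\subsection{Generalized Kernel}

Let $F_1=\rho'/\rho=\eta/r$. Differentiating \eqref{e:ric} gives
\begin{equation}\label{e:F1}
 (r^2\cL+1)F_1=\frac{2m^2}r .
\end{equation}
The translation and boost modes are $e_1=(F_1,m/r)$ and $e_2=(0,r)$. They
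satisfy
\begin{equation}\label{e:chain}
 L_1e_1=0,\quad L_1e_2=-2\sigma_1e_1,\quad \cS[e_1]=0,\quad
 \cS(e_1,e_2)=-\int u\,r\,dr\neq0 .
\end{equation}
The phase mode is $(0,1)\in\ker L_0$.

\begin{rem}\label{r:saddle}
Replacing $F_1$ by $|F_1|$ in $e_1$ changes $\cB_1$ from $0$ to
$-8m^2\int_{r>R}u|\eta|r^{-2}ds<0$. Since the first harmonic is tangent to the
mass constraint, the soliton does not minimize the energy at fixed mass, even
locally.
\end{rem}

\section{Bilinear Forms and the Spectral Property}\label{s:forms}

Let $R_*=R/e^2$ and $\mu_0=2m/R_*^2$. Note that $\mu_0$ is small with $\eps$.
We call a form positive if it is strictly positive on all nonzero vectors.

\begin{prop}[Spectral property]\label{p:spec}\mbox{}
\begin{enumerate}
\item[(i)] If $|j|\geq2$, then $\cB_j$ is positive on $\cX_j$.
\item[(ii)] $\cB_1+\mu_0\cS$ is positive on $\{v\in\cX_1:F(R_2)=0\}$.
\item[(iii)] $\cA$ is positive on $\{F:(F,0)\in\cX_0,\ \inner F1=0\}$.
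\end{enumerate}
\end{prop}

\subsection{Hardy Inequalities}

Let $\alpha$ be piecewise $C^1$ on the support of a test function $F$, with
all its jumps downward. Expanding $\int u(\dot F-\alpha F)^2ds\geq0$ gives
\begin{equation}\label{e:hardy}
 \int u\dot F^2\,ds\geq\int u\,H(\alpha)F^2\,ds,\qquad
 H(\alpha)=-\dot\alpha-2\eta\alpha-\alpha^2 .
\end{equation}
We shall find functions $a,b$ with
\begin{equation}\label{e:ab}
 \cA[F]+j^2\!\int uF^2ds\geq\int uaF^2ds,\qquad
 \int u(\dot G^2+j^2G^2)ds\geq\int ubG^2ds .
\end{equation}
If $a>0$ and $ab>\Gamma^2$ almost everywhere, for some function
$\Gamma\geq0$, it follows that
\begin{equation}\label{e:crit}
 \cA[F]+\int u\big(\dot G^2+j^2(F^2+G^2)-2\Gamma|FG|\big)ds
 \geq\int u\,q\,(F^2+G^2)\,ds
\end{equation}
with a weight $q$ that is positive almost everywhere. By density and Fatou's
lemma, any continuous form on $\cX_j$ that dominates the left side on test
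functions is then positive.

We also use partitions $\chi_1^2+\chi_2^2=1$, in which $\chi_1$ falls from $1$
to $0$ over an interval of unit length in $s$. They satisfy
\begin{equation}\label{e:ims}
 \cA[F]=\cA[\chi_1F]+\cA[\chi_2F]-\int u(\dot\chi_1^2+\dot\chi_2^2)F^2ds,
 \qquad \dot\chi_1^2+\dot\chi_2^2\leq C .
\end{equation}

\subsection{The Amplitude Form}

If $F$ is supported in $(0,R)$ or in $(R,\infty)$, and $f=F/F_1$, then
\eqref{e:F1} gives
\begin{equation}\label{e:gs}
 \cA[F]=\int\Big(\rho'^2\dot f^2+\Big(\frac{2m^2}\eta-1\Big)uF^2\Big)ds .
\end{equation}
The next lemma avoids the zero of $F_1$ at $R$.

\begin{lem}\label{l:outer}
Let $\lambda\geq4$, and let $F$ be supported in $r\geq80m^2$. Then
\[
 \cA[F]+\int uF^2ds\geq
 \int_{r<R_2}u\min\Big\{r^2,\frac{\lambda m^2}{|\eta|}\Big\}F^2ds
 -C\lambda m^2\int_{r>R_2}\frac{uF^2}r\,ds .
\]
\end{lem}

\begin{proof}
The function $\Phi=\lambda m^2r^{-3}-F_1$ is positive for $r\geq80m^2$, by
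Lemma \ref{l:slope}(b). By \eqref{e:F1},
\[
 \frac{(r^2\cL+1)\Phi}{\Phi}
 =m^2\,\frac{\lambda\big(D+(6\eta-8)r^{-2}\big)-2}{\lambda m^2r^{-2}-\eta}.
\]
For $r<R_2$ the numerator is at least $3\lambda-2\geq2\lambda$, and the
denominator is at most $\lambda m^2r^{-2}+|\eta|$. For $r>R_2$ the numerator
is at least $-C\lambda$, and the denominator is at least $cr$. Apply
\eqref{e:hardy} with $\alpha=\dot\Phi/\Phi$.
\end{proof}

The form $\cA$ has a negative direction, which moves the outer edge of the
drop. It can be removed by a constraint or by a penalty. For an absolute
constant $0<\kappa\leq1$, to be fixed in Section \ref{s:emb}, let
\[
 \cA_\kappa[F]=\cA[F]+\kappa\int_{r>R_2}ur^2F^2ds .
\]

\begin{lem}\label{l:pin}
If $F(R_2)=0$, then
\begin{equation}\label{e:pin}
 \cA[F]\geq\int_{r<R_*}\Big(\rho'^2\dot f^2
 +\Big(\frac{2m^2}\eta-1\Big)uF^2\Big)ds+c\int_{r>R_*}ur^2F^2ds .
\end{equation}
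The same lower bound holds for $\cA_\kappa[F]$, with no condition on $F(R_2)$.
\end{lem}

\begin{proof}
Suppose first that $F$ is supported in $r\geq R_*$. We claim that the form is
at least $c\int ur^2F^2ds$.

Let $F(R_2)=0$. On $(R_*,R_2)$ the claim follows from $D\geq3$. On
$(R_2,\infty)$ we have $c\leq|F_1|\leq2$ and $(ru)'\leq-c\,ru$. Since
$f(R_2)=0$, integration by parts and the Cauchy--Schwarz inequality give
$\int_{R_2}^\infty f^2u\,r\,dr\leq C\int_{R_2}^\infty f'^2u\,r\,dr$. The claim
now follows from \eqref{e:gs}, because $|2m^2/\eta-1|\leq C\ll r^2$ there.

For $\cA_\kappa$, Lemma \ref{l:outer} with $\lambda=4$ gives
$\cA[F]\geq-C\int uF^2ds$. We also have $\cA[F]\geq\int ur^2DF^2ds$. Combining
these with weights $1-\kappa/2$ and $\kappa/2$ yields
$\cA_\kappa[F]\geq\int u(\kappa r^2/3-C)F^2ds$, which proves the claim.

For general $F$, use \eqref{e:ims} on $[R_*,eR_*]$, and apply \eqref{e:gs} to
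$\chi_1F$. On that interval $2m^2/\eta\geq r^2$, so the error term is
absorbed.
\end{proof}

All terms on the right of \eqref{e:pin} are nonnegative, and $2m^2/\eta>1$, by
Lemma \ref{l:slope}(a).

\subsection{The Higher Harmonics}

We prove \eqref{e:crit} with $\Gamma=2mj$ for all $j\geq2$. This implies
Proposition \ref{p:spec}(i). The left side of \eqref{e:crit} exceeds its value
for $j=2$ by
\[
 (j-2)\int u\big((j+2)(F^2+G^2)-4m|FG|\big)ds,
\]
which is nonnegative if $j\geq2m-2$. We may therefore assume that
\[
 2\leq j\leq\max\{2,2m-2\},\qquad k:=j-1\leq2m .
\]
Let $R_3=\Lambda m^2\geq R_1$, where $\Lambda\geq80$ is a large absolute
constant, chosen before the bound on $\eps$. We construct multipliers $\alpha$
on $(0,R)$ and $\beta$ on $(0,\infty)$, and put
\[
 a_{\rm in}=j^2+r^2D+H(\alpha),\qquad b=j^2+H(\beta).
\]
In Steps 1 and 2 we show that $a_{\rm in}>0$ and $a_{\rm in}b>4m^2j^2$ on
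$(0,R_3)$. Let $\alpha_0=\dot F_1/F_1$. By \eqref{e:F1}, for any $p$,
\begin{equation}\label{e:H}
\begin{aligned}
 r^2D+H(\alpha_0+p)&=\frac{2m^2}\eta-1
 -\frac{\partial_s(\rho'^2p)}{\rho'^2}-p^2,\\
 H(-1+p)&=2\eta-1-\frac{r^2}u\,\partial_s\Big(\frac{up}{r^2}\Big)-p^2 .
\end{aligned}
\end{equation}

If $m=1$, then $j=2$, and we take $\alpha=\alpha_0$, and $\beta=-1$ on
$(0,R_3)$. This gives $a_{\rm in}b=(3+2/\eta)(3+2\eta)\geq25>16$, and we go on
to Step 3. In Steps 1 and 2 we assume $m\geq2$.

\medskip\noindent
\emph{Step 1: the core, $0<r<R_1$.} Let $\vartheta=3/10$ and
\[
 d=\delta ry,\qquad \zeta=z-d,\qquad
 \gamma=\vartheta\Big(1-\frac\zeta{m^2}\Big),\qquad
 \alpha=\alpha_0-\frac{k\zeta}{\eta^2},\qquad \beta=-j+k\gamma .
\]
Since $u\zeta/r^2=\rho'^2-W-\delta u(2-u)$, equation \eqref{e:ode} gives
\[
 \partial_s\Big(\frac{u\zeta}{r^2}\Big)
 =\frac{2u}{r^2}\big(m^2\eta-\eta^2-2d\eta\big).
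\]
Using $\rho'^2=u\eta^2/r^2$ in \eqref{e:H}, we find $\eta^2a_{\rm in}=E+X$ and
$m^2b=E+Y$, where
\begin{align*}
 E&=2jm^2\eta,\\
 X&=k^2\big(\eta^2-\zeta^2/\eta^2\big)-4kd\eta,\\
 Y&=k^2m^2\gamma(2-\gamma)+2k\vartheta(m^2-\eta^2)-4k\vartheta d\eta .
\end{align*}
The required inequalities are thus equivalent to
\begin{equation}\label{e:schur}
 E+X>0,\qquad Y+h(X)>0,\qquad\text{where } h(X)=\frac{EX}{E+X}.
\end{equation}

Let $X_0,Y_0,\gamma_0$ be the values obtained by putting $d=0$. By Lemmas
\ref{l:slope} and \ref{l:core}, we have $|z|\leq\eta^2$ and $-2m^2<z<m^2$.
Hence $0\leq X_0\leq k^2\eta^2$ and $0<\gamma_0<1$. Also $E\geq j\eta^2$,
because $\eta<2m^2$. Therefore
\[
 h(X_0)\geq\frac{j}{k^2+j}X_0
 =k\,\frac{k^2+k}{k^2+k+1}\Big(\eta^2-\frac{z^2}{\eta^2}\Big)
 \geq\frac{2k}3\big(\eta^2-|z|\big).
\]
If $z\geq0$, then $\eta^2-|z|=y^2$, and $\gamma_0(2-\gamma_0)\geq\gamma_0$
gives
\[
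 \frac{Y_0+h(X_0)}k\geq\frac{y^2}{15}+\frac9{10}(m^2-z).
\]
If $z<0$, then
\[
 \frac{Y_0+h(X_0)}k\geq\frac{\eta^2}{15}
 +m^2\Big[\frac35+\gamma_0(2-\gamma_0)+\frac{2z}{3m^2}\Big]
 \geq\frac{\eta^2}{15}+\frac{m^2}4 .
\]
Indeed, the bracket is concave in $z$. It equals $1.11$ at $z=0$ and exceeds
$0.25$ at $z=-2m^2$. In both cases,
\begin{equation}\label{e:margin}
 Y_0+h(X_0)\geq ck\Sigma,\qquad \Sigma:=y^2+m^2-z>0 .
\end{equation}

We now restore $d$. Since $r\leq Cm^2$, we have $d\leq C\eps y\leq C\eps\eta$.
Together with $c\leq\eta<2m^2$ and $k\leq2m$, this gives
\[
 |X-X_0|+|Y-Y_0|\leq Ck^2d+Ckd\eta\leq Ckd(m+\eta)\leq C\eps E .
\]
We also have $d(m+\eta)\leq C\eps\Sigma$. To see this, note that
$\eta\leq y+m$ and $dy\leq C\eps y^2$, so that only $dm$ has to be estimated.
Where $u\leq3/5$ we have $r\leq\frac52y$, and $dm\leq C\eps y^2$. Where
$u\geq3/5$ we have $m^2-z\geq m^2/4$, and $dm\leq C\eps ym\leq C\eps\Sigma$.
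Finally, $0<h'\leq4$ on $[-E/2,\infty)$. So \eqref{e:schur} follows from
\eqref{e:margin} when $\eps$ is small.

\medskip\noindent
\emph{Step 2: $R_1<r<R_3$.} Let $u_1=u(R_1)$. We take $\alpha=\alpha_0$ on all
of $(R_1,R)$, and define $\beta$ on $(R_1,R_3)$ by
\[
 u\beta=u_1(-j+k\vartheta)-j^2(u-u_1).
\]
Both multipliers jump downward at $R_1$, because $\zeta(R_1)<0$. We obtain
\[
 a_{\rm in}=j^2-1+\frac{2m^2}\eta,\qquad b=j^2-\beta^2+2j^2\eta .
\]
So it suffices to show that $|\beta|<j$. Now
$u(\beta+j)=k\big(\vartheta u_1-j(u-u_1)\big)$, which shows that $\beta<0$.
By \eqref{e:edge} and $u\leq1+\delta/2$,
\[
 \vartheta u_1-j(u-u_1)\geq
 \frac{\vartheta(2m^2-1)-(2m-2)}{2m^2}-C\eps\geq\frac1{80}-C\eps ,
\]
since the fraction increases with $m\geq2$ and equals $1/80$ at $m=2$. Hence
\begin{equation}\label{e:beta}
 -(1-c)j\leq\beta<0 .
\end{equation}
This also holds for our choice of $\beta$ when $m=1$.

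\medskip\noindent
\emph{Step 3: the phase for $r>R_3$.} Let
\[
 \beta=\min\big\{j/2,\ \beta(R_3)+c_1j\log(r/R_3)\big\},
\]
with $c_1$ small compared with the constant in \eqref{e:beta}. Then
$j^2-\beta^2-\dot\beta\geq cj^2$. On $(R_3,R)$ we have
$0<\eta\leq2/\Lambda^2$, so the term $2\eta\beta$ is negligible for large
$\Lambda$. Since $R/R_3\geq c/(\Lambda\eps)$, we have $\beta=j/2$ for
$r\geq R$, and there $-2\eta\beta=j|\eta|$. Thus $b\geq c(j^2+j|\eta|)$ for
$r>R_3$, and
\begin{equation}\label{e:need}
 \frac{4m^2j^2}b\leq C_0\min\Big\{m^2,\frac{jm^2}{|\eta|}\Big\}
 \qquad(r>R_3),
\end{equation}
with an absolute constant $C_0\geq1$ that does not depend on $\Lambda$.

\medskip\noindent
\emph{Step 4: the amplitude for $r>R_3$.} Use \eqref{e:ims} on $[R_3,eR_3]$.
Apply \eqref{e:hardy} with $\alpha$ to $\chi_1F$, and Lemma \ref{l:outer} with
$\lambda=2C_0j$ to $\chi_2F$. This gives \eqref{e:ab} with $a=a_{\rm in}$ on
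$(0,R_3)$ and
\[
 a\geq\begin{cases}
 r^2-C,&R_3<r<eR_3,\\
 \min\{r^2,\,2C_0jm^2/|\eta|\},&eR_3<r<R_2,\\
 j^2-1-Cjm^2/r,&r>R_2 .
 \end{cases}
\]
In the first two ranges, $a$ exceeds the right side of \eqref{e:need} if
$\Lambda$ is large. In the third range, that right side is at most
$Cjm^2/r\leq Cj\eps$, while $j^2-1\geq3j/2$. Hence $a>0$ and $ab>4m^2j^2$
everywhere, as required.\qed

\subsection{The First Harmonic}

The cross term in $\cB_1+\mu_0\cS$ is $-4m\int u(1-r^2/R_*^2)FG\,ds$. We prove
\eqref{e:crit} with
\begin{equation}\label{e:gam1}
 j=1,\qquad \Gamma=2m\,|1-r^2/R_*^2|,
\end{equation}
when $F(R_2)=0$. This implies Proposition \ref{p:spec}(ii). The same proof
gives the inequality for all $F$ when $\cA$ is replaced by $\cA_\kappa$.

By Lemma \ref{l:pin}, we may take $a=2m^2/\eta$ for $r<R_*$ and $a=cr^2$ for
$r>R_*$. With a large absolute constant $K$, let
\[
 \beta=\frac{r^2-R_*^2}{r^2+R_*^2}\quad(r\leq R_*),\qquad
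 \beta=\frac{r-R_*}{KR_*}\quad(r\geq R_*),\qquad b=1+H(\beta).
\]
For $r<R_*$ we have $\dot\beta=1-\beta^2$, so $b=-2\eta\beta$. With
$\tau=r^2/R_*^2\in(0,1)$,
\[
 ab=4m^2\,\frac{1-\tau}{1+\tau}>4m^2(1-\tau)^2=\Gamma^2 .
\]
For $r>R_*$ we have $b=1-\beta^2-r/(KR_*)-2\eta\beta$. On $(R_*,R_2)$ this is
at least $1/2$, because $R_2\leq CR_*$ and $\eta\leq2m^2/r^2$. For $r>R_2$,
the term $-2\eta\beta\geq cr^2/(KR_*)$ dominates the two negative terms, since
$R_*$ is large. Hence $b\geq cr^2/R_*^2$ for all $r>R_*$, and there
\[
 ab\geq\frac{cr^4}{R_*^2}>\frac{4m^2r^4}{R_*^4}\geq\Gamma^2 .\tag*{\qed}
\]

\subsection{The Zeroth Harmonic}

We first show that
\begin{equation}\label{e:mass}
 \inner F1^2\leq C(m^6+R^2)\,\cA[F]\qquad\text{if }F(R_2)=0 .
\end{equation}
We split $\inner F1=\int ur^2F\,ds$ into three parts and use \eqref{e:pin}.

For $r>R_*$, the Cauchy--Schwarz inequality bounds the integral by
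$CR\,\cA[F]^{1/2}$.

Where $r<R_*$ and $u\geq2/5$, we have $2m^2/\eta-1\geq cm^2/\eta$. The square
of this part is therefore at most $C\cA[F]\,m^{-2}\int_{r<R_*}u\eta r^4ds$. The
range $r<80m^2$ contributes at most $Cm^8$ to the last integral, since
$2u\eta\,ds=du$. The remaining range contributes at most $Cm^2R^2$, by Lemma
\ref{l:slope}(b).

For the last part, note that where $r<R$ and $u\leq0.45$ we have $r\leq4m^2$,
and also $r<R_1$ by \eqref{e:edge}. Thus $\rho'\geq c\rho$ there. The set
$\{0.4\leq u\leq0.45\}$ contributes at least $cm^{-2}\int f^2du$ to the right
side of \eqref{e:pin}. So it contains a point $r_0$ with
$f(r_0)^2\leq Cm^2\cA[F]$. Since $uF=\frac12u'f$,
\[
 2\int_0^{r_0}u|F|\,r\,dr\leq r_0|f(r_0)|+\int_0^{r_0}|f'|\,u\,r\,dr
 \leq Cm^3\cA[F]^{1/2}.
\]
This proves \eqref{e:mass}.

Next let $\Phi=-\chi F_1$, where $\chi$ is a smooth cutoff that rises from $0$
to $1$ on $[R-2,R-1]$. On $[R-2,R]$ we have $0\leq F_1\leq Cm^2R^{-3}$. The
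equation \eqref{e:F1} then gives $|F_1'|\leq Cm^2R^{-3}$ there. Since
$|\Phi|\leq2$, it follows from \eqref{e:F1} that $|\cL\Phi|\leq CR^{-2}$, and
$\cL\Phi$ is supported in $r>R_*$. Moreover,
$\int_R^\infty u\Phi\,r\,dr=\frac12\int_R^\infty|u'|\,r\,dr$ is comparable to
$R$. Hence
\[
 \inner\Phi1\geq cR,\qquad |\cA[\Phi]|\leq C/R,\qquad
 \inner{\cL\Phi}{\cL\Phi}\leq C/R^2 .
\]
Let $\inner F1=0$, and write $F=p\,\Phi+\tilde F$ with $p\in\R$ and
$\tilde F(R_2)=0$. By \eqref{e:pin},
\[
 \cA[F]\geq\cA[\tilde F]-\frac{C|p|}R\,\cA[\tilde F]^{1/2}-\frac{Cp^2}R
 \geq\frac12\cA[\tilde F]-\frac{Cp^2}R .
\]
The constraint and \eqref{e:mass} give $p^2R^2\leq C(m^6+R^2)\cA[\tilde F]$.
So $p^2/R\leq C(\eps^3+R^{-1})\cA[\tilde F]$, and
$\cA[F]\geq\frac14\cA[\tilde F]$. The right side vanishes only if $\tilde F=0$,
and then $p=0$ as well. This proves Proposition \ref{p:spec}(iii).\qed

\section{Spectral Properties of the Linearized Hamiltonian}\label{s:spec}

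\subsection{Natural Orthogonality Conditions and Linear Stability}

By \eqref{e:gs}, the function equal to $F_1$ for $r>R$ and to $0$ for $r<R$ is
a negative direction for $\cA$. If $\cL$ had a kernel, $\cA$ would be
nonpositive on a plane, contrary to Proposition \ref{p:spec}(iii). The
essential spectrum of $\cL$ is $[1-\delta,\infty)$, so $F_*=\cL^{-1}1$ is well
defined. We have $\inner{F_*}1=\cA[F_*]$, and this is nonzero by Proposition
\ref{p:spec}(iii).

Let $\cN$ be spanned by $(0,1)$ and $(F_*,0)$ in $\cX_0$, by $e_1$ and $e_2$
in $\cX_1$, and by the corresponding two vectors in $\cX_{-1}$. Then $\cN$ is
invariant, and $(JL)^2\cN=0$. By \eqref{e:chain} and the previous paragraph,
$\cS$ is nondegenerate on $\cN$. Its $\cS$-orthogonal complement $\cU$ is
therefore closed and invariant, and $\cX=\cN\oplus\cU$.

Consider the conserved form $\tilde\cB$ on $\cX$ which equals
$\cB_{\pm1}\pm\mu_0\cS$ on $\cX_{\pm1}$ and $\cB_j$ on every other $\cX_j$. We
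claim that it is positive on $\cU$.

For $|j|\geq2$ this is Proposition \ref{p:spec}(i).

On $\cU\cap\cX_0$ we have $\inner F1=\inner G{F_*}=0$. The part of the form
that involves $F$ is positive by Proposition \ref{p:spec}(iii). The part
$\int u|\dot G|^2ds$ vanishes only for constant $G$, and nonzero constants are
excluded because $\inner1{F_*}\neq0$.

On $\cX_1$, \eqref{e:chain} gives $\tilde\cB[e_1]=0$ and
$\tilde\cB(e_1,e_2)\neq0$. So the span of $e_1$ and $e_2$ contains a vector
$e$ with $\tilde\cB[e]<0$. By \eqref{e:chain} again, every
$v\in\cU\cap\cX_1$ is $\tilde\cB$-orthogonal to $e$. If such a $v\neq0$ had
$\tilde\cB[v]\leq0$, the form would be nonpositive on the plane spanned by $e$
and $v$. That plane contains a nonzero vector with $F(R_2)=0$, contrary to
Proposition \ref{p:spec}(ii). The case $j=-1$ is symmetric.

Since $\mu_0<1-\delta$, the form $\tilde\cB$ is the square of a norm
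equivalent to that of $\cX$, plus the terms that contain the decaying
potentials $N-N(0)$ and $D$. These terms are weakly continuous. A form of this
type that is positive on a closed subspace is coercive there. Thus
$\tilde\cB$ defines an equivalent norm on $\cU$ which is conserved by
$e^{tJL}$. This proves the first assertion of Theorem \ref{t:main}.\qed

\subsection{Absence of Embedded Eigenvalues}\label{s:emb}

Suppose that $JL$ has an eigenvalue $-i\mu$ with $\mu>1-\delta$. The other
sign reduces to this one by complex conjugation. For some $j\in\mathbb Z$
there is then a nonzero real $v\in\cX_j$ with $(L_j+\mu\sigma_1)v=0$, that is,
\begin{equation}\label{e:eig}
 \cD F=\Big(\frac{j^2}{r^2}+D\Big)F+\Omega G,\qquad
 \cD G=\frac{j^2}{r^2}G+\Omega F,\qquad \Omega=\mu-\frac{2mj}{r^2}.
\end{equation}
The functions $h_\pm=\sqrt r\rho(F\pm G)$ solve
$h_\pm''=(1-\delta\pm\mu)h_\pm$, up to terms with coefficients $O(r^{-2})$ at
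infinity. By Levinson's theorem \cite[Chapter 3]{CL}, the solutions that are
square integrable near infinity form a line. After normalization,
$h_+\sim e^{-r\sqrt{1-\delta+\mu}}$ and $h_-=o(h_+)$, with the corresponding
asymptotics for the derivatives.

Let $(r_0,\infty)$, $r_0\geq0$, be the largest half line on which $F$, $G$ and
$\Omega$ are all positive. On it $(ruG')'>0$, and $ruG'\to0$ at infinity.
Hence $G'<0$ on $(r_0,\infty)$.

\medskip\noindent
\emph{Step 1: if $|j|\leq1$, then $G\geq cF$ for $r>\max\{r_0,R_2\}$.} In this
range $\mu/2\leq\Omega\leq2\mu$ and $|1+2\eta|\leq Cr$. Let $P=F+G$. By
\eqref{e:eig}, $p=P'/P$ satisfies $p'\leq C\mu-p^2/2$. Since $p$ does not blow
up, $p\geq-C\sqrt\mu$. So $P\geq c_2P(r)$ on $I=[r,r+\mu^{-1/2}]$, with an
absolute constant $c_2>0$. If $G(r)\geq c_2P(r)/2$, we are done. Otherwise
$F\geq c_2P(r)/2$ on $I$, because $G$ decreases. The weight $ru$ varies by a
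bounded factor on $I$. Integrating $(ruG')'\geq ru\Omega F$ twice from the
right end of $I$ then gives $G(r)\geq cP(r)$.

We fix $\kappa$ so that $\Omega G\geq\kappa F$ in this range.

\medskip\noindent
\emph{Step 2: either $r_0=0$ or $\Omega(r_0)=0$.} If not, then $F(r_0)=0$.
Let $\hat F$ equal $F$ for $r>r_0$ and $0$ for $r<r_0$. The first equation of
\eqref{e:eig} gives
\[
 \cA[\hat F]+j^2\int u\hat F^2ds+\int ur^2\Omega\hat FG\,ds=0 .
\]
If $|j|\geq2$, the left side is at least $\cB_j[(\hat F,0)]>0$. If $|j|\leq1$,
it is at least $\cA_\kappa[\hat F]$, which is positive by Lemma \ref{l:pin}.
Both are contradictions.

\medskip\noindent
\emph{Step 3: conclusion.} If $j\leq0$, then $\Omega>0$ everywhere, so
$r_0=0$. Then $-ruG'$ is bounded below by a positive number near the origin,
and $\rho G$ grows at least like $r^{-m}$. This is impossible, since an
eigenfunction belongs to $H^2(\R^2)$ and is bounded.

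If $j\geq1$, then $r_0^2=2mj/\mu$, and
\[
 0=\cB_j[v]+\mu\cS[v]=\cB_j^\mu[v]+2\int_{r>r_0}ur^2\Omega FG\,ds,
\]
where $\cB_j^\mu[v]=\cB_j[v]+2\int u\min\{\mu r^2,2mj\}FG\,ds$. The form
$\cB_j^\mu$ is continuous on $\cX_j$, and its cross term is
$-2\int u(2mj-\mu r^2)_+FG\,ds$. For $j\geq2$ it is positive by \eqref{e:crit}
with $\Gamma=2mj$. The integral over $r>r_0$ is positive too, which is a
contradiction. For $j=1$, that integral is at least
$\kappa\int_{r>R_2}ur^2F^2ds$, by Step 1. Since $\mu\geq\mu_0$, the function$(2m-\mu r^2)_+$ is bounded by the $\Gamma$ of \eqref{e:gam1}. The version of
\eqref{e:crit} with $\cA_\kappa$ therefore gives a contradiction. This
completes the proof of Theorem \ref{t:main}.\qed

\subsection{Orbital Stability}

Equation \eqref{e:nls} is globally well posed in $H^1(\R^2)$ \cite{Caz}, and
it preserves the symmetry in Theorem \ref{t:orb}. The mass and the action
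$\int|\nabla\Psi|^2+W(|\Psi|^2)\,d\bx$ are conserved. The soliton is a
critical point of the action, with second variation $2\inner{L\phi}\phi_{L^2}$.
A symmetric perturbation contains only harmonics $j\in n\mathbb Z$, so
$j=\pm1$ does not occur. By Proposition \ref{p:spec}(i), (iii) and the
compactness argument above,
\[
 \inner{L\phi}\phi_{L^2}\geq c_{\rho}\|\phi\|_{\cX}^2
 \qquad\text{if }\int\rho\phi_1\,d\bx=\int\rho\phi_2\,d\bx=0,
\]
with $c_\rho>0$ depending on the soliton.

We conclude as in \cite{We,GSS}. While the solution is near the orbit, we
choose its phase so that $\int\rho\phi_2\,d\bx=0$. Conservation of mass gives
$\int\rho\phi_1\,d\bx=O(\nu'+\|\phi\|_\cX^2)$. Expanding the action then yields
$\|\phi(t)\|_\cX^2\leq C_\rho(\nu'^2+\|\phi(t)\|_\cX^3)$, and a continuity
argument proves Theorem \ref{t:orb}.\qed

\section{Discussion}

The following heuristic, which is not used in the proofs, explains why a core
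of large spin does not split. When $\delta=0$, the two wells of $W$ have equal
depth, and the core is a bubble of vacuum. Up to a constant, its energy is a
multiple of its perimeter minus a multiple of the logarithm of its capacity.
Among connected sets of given perimeter, the disc has the largest capacity, so
the round bubble is stable. Steps 1 and 2 in Section \ref{s:forms} show that
this conclusion survives for a diffuse interface, down to $m=2$.

We have not computed $c_0$. The condition $\delta m^2\ll1$ says that the outer
radius of the drop is large compared with the inner one. The computations in
\cite{PW} show instability at lower frequencies, and we do not prove this.

Nonlinear stability without symmetry also remains open. The correction
$\mu_0\cS$ comes from the angular momentum, which is not continuous on $H^1$,
and we can use it only one harmonic at a time. For NLS with a potential,
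Cuccagna and Maeda \cite{CM} explain how radiation can slowly destabilize a
spectrally stable vortex, under a Fermi golden rule hypothesis. In the present
setting such a drift would have to break every rotational symmetry, by Theorem
\ref{t:orb}.

\appendix
\section{Proof of the Estimates on the Profile}\label{s:app}

\subsection{Proof of Lemma \ref{l:shape}}

Let $\xi=\rho'^2-W(u)$ and $\Pi=m^2u-r^2\xi$. By \eqref{e:ode},
\begin{equation}\label{e:xi}
 \xi'=-\frac{2\rho'^2}r+\frac{m^2u'}{r^2}=\frac{(m^2-\eta)u'}{r^2},\qquad
 \Pi'=2rW,\qquad \xi(\infty)=\Pi(0)=0 .
\end{equation}
If $r'=\infty$, or if $r'>r$ and $u(r')=u(r)$, integration by parts gives
\begin{equation}\label{e:xi2}
 \xi(r)-\xi(r')=\int_r^{r'}\Big(\frac{2\rho'(\tau)^2}\tau
 +2m^2\,\frac{u(r)-u(\tau)}{\tau^3}\Big)d\tau .
\end{equation}

\emph{Local maxima.} If $\rho'=\rho''=0$ at a point, then
$\rho'''=-2m^2\rho/r^3<0$ there, and $\rho'<0$ on both sides. So the zeros of
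$\rho'$ are isolated, and an interval on which $\rho'>0$ ends at a strict local
maximum $r$. The function $u$ never returns to the value $u(r)$. Indeed, at a
first return the left side of \eqref{e:xi2} would be $-\rho'(r')^2$, while the
right side is positive. Consequently $\xi(r)>0$ at every local maximum.

\emph{The size of $R$.} Let $R$ be the first zero of $\rho'$. Then
$W(u(R))=-\xi(R)<0$ and $N(u(R))\leq-m^2/R^2$. It follows that
\[
 1-\sqrt\delta<u(R)\leq1+\delta/2,\qquad m^2/R^2\leq C\sqrt\delta,\qquad
 \xi(R)\leq2\delta .
\]
Since $N$ increases for $u\geq2/3$, we have
$(r\rho')'\leq m^2r(r^{-2}-R^{-2})\rho$ for $r\geq R$, as long as $u\geq2/3$.
Thus $u$ decreases strictly, and it reaches $2/3$ at a radius $\tilde R\leq CR$.
By \eqref{e:xi2}, $\xi\geq-C\sqrt\delta$ on $(R,\tilde R)$. So $|\rho'|\geq c$
on the part of this interval where $u\leq3/4$. Using \eqref{e:xi2} again,
$2\delta\geq\xi(R)\geq c/\tilde R$. Hence $R\geq c/\delta$.

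\emph{There is no second maximum.} Otherwise, let $(r',r'')$ be the first
maximal interval beyond $R$ on which $\rho'>0$. Then $u(r')\leq2/3$, so
$\xi(r')<0<\xi(r'')$ and $\Pi(r')>0$. Let $r_0$ be the first zero of $\xi$ in
this interval. There $\eta\leq m^2$ by \eqref{e:xi}, so
$W=\rho'^2\leq um^4/R^2$, which forces $u(r_0)\geq3/4$. On $(r',r_0)$ we have
$0<\rho'<\sqrt W$. Therefore
\[
 2m^2\geq\Pi(r_0)\geq2R\int_{\rho(r')}^{\rho(r_0)}\sqrt W\,d\rho\geq cR ,
\]
which contradicts $R\geq cm^2/\eps$.

So $\rho'\leq0$ on $(R,\infty)$, and \eqref{e:xi2} gives $\rho'^2>W$ there.
Define $R_2\in(R,\tilde R)$ by $u(R_2)=0.95$. Then $\eta\leq-cr$ for
$r\geq R_2$. The function $F_1$ satisfies $F_1'=m^2/r^2+N-F_1^2-F_1/r$. If it
reached $-2$ at some $r\geq R$, it would blow up at a finite radius. This
proves (b).

\emph{The maximum exceeds one.} Integrating \eqref{e:xi} from $r<R$ to $R$
gives $\Pi\leq m^2u(R)\leq2m^2$ on $(0,R)$. Let $r_0<R$ be the point where
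$u=1/2$. While $u\leq3/4$ we have $\Pi>0$, and so $\rho'^2\leq W+m^2u/r^2$. If
$r_0\geq m$, then $u$ needs an interval of length at least $c$ to rise from
$1/2$ to $3/4$. On that interval $\Pi$ gains at least $cr_0$. Hence
$r_0\leq Cm^2$ in any case. If $u(R)\leq1$, then on $[R/2,R]$ we would have
$N\leq-\delta$ and $m^2/r^2\leq\delta/2$, so that
$(\sqrt r\rho)''\leq-\frac\delta2\sqrt r\rho$. By Sturm's comparison theorem,
$R\leq C\delta^{-1/2}$, a contradiction.\qed

\subsection{Proof of Lemma \ref{l:slope}}

We have $uz=r^2(\rho'^2-V)$ and
\begin{equation}\label{e:yz}
 \dot y=y-2ru\eta,\qquad \dot z=2\eta(m^2-\delta r^2-\eta-z)+2z .
\end{equation}
Hence $\partial_s\big(u(m^2-z)\big)=2u(y^2+\delta r^2\eta)>0$ on $(0,R)$, which
gives $z<m^2$.

As in Modica's treatment of phase transitions \cite{Mo}, we use
$V+\rho'^2\geq(1-u)u'$. On $(0,R_e)$ it gives
\[
 \big(r(V-\rho'^2)\big)'=V+\rho'^2-\Big(\frac{m^2}r-\delta r\Big)u'
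 \geq(1-u)u'-\frac{m^2u'}r .
\]
Integrating from $r$ to $R_e$, where $V=0$, we obtain
\begin{equation}\label{e:K}
 -uz\leq(1-u)(m^2-y/2)\qquad(0<r<R_e).
\end{equation}

We now bound $y$ and $\eta$ on $(0,R_e)$. If $z<0$, then \eqref{e:K} gives
$\eta<y<2m^2$. If $y\leq m^2$, then $\eta^2<m^4+m^2\leq4m^4$. Suppose finally
that $y>m^2$ and $z\geq0$ at a point. At any such point $\eta\geq y$, so
\eqref{e:yz} gives $\dot z\leq-2y(y-m^2)<0$ and $\dot y\leq y$. Going backward
in $r$, the condition $z\geq0$ therefore persists until $y=m^2$. Moreover
$z+(y-m^2)^2$ is nonincreasing in $r$ on that interval. Hence
$z+(y-m^2)^2<m^2$. This gives $y<m^2+m\leq2m^2$ and
$\eta^2<2m^2y+m^2-m^4<4m^4$.

By convexity, $N\leq0$ for $1/3\leq u\leq u(R)$. In this range
$\partial_s\big(u(\eta^2-m^2)\big)=2u\eta r^2N\leq0$ on $(0,R)$. So
$\eta^2\leq m^2+(4m^4-m^2)/(3u)$, which is at most $3.5m^4$ when $u\geq2/5$.
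This proves (a).

The bound $y<2m^2$ gives $u\geq0.95$, and hence $D\geq3.2$, on $[40m^2,R_2]$.
On $[40m^2,R]$, the function $m^2r^{-3}+e^{-(r-40m^2)}$ is a supersolution of
$(\cL+r^{-2})F=2m^2r^{-3}$, and it exceeds $F_1$ at both endpoints. By
\eqref{e:F1} and the maximum principle, it exceeds $F_1$ throughout. For
$r\geq80m^2$ its second term is at most $r^{-3}$. This proves (b).\qed

\subsection{Proof of Lemma \ref{l:core}}

Let $R_1\leq R_e$ be maximal such that $y<\sqrt2\eta$ on $(0,R_1)$.

\emph{Location of $R_1$.} Let $K$ be a large absolute constant, and suppose
that $R_1=R_e$ or $R_1\geq eKm^2$. On $(4m^2,R_1)$ we have $u\geq1/2$, and so
$(1-u)'\leq-(1-u)/\sqrt2$. Therefore $r^2(1-u)\leq m^2/8$ on
$I=[Km^2,eKm^2]$. By \eqref{e:ric}, $\dot\eta\geq\frac12-\eta^2$ on $I$, where
$\eta>0$. It follows that $\log u$ increases over $I$ by at least
$2\log\cosh(1/\sqrt2)$. This contradicts $1-1/(8K^2)\leq u\leq1+\delta$. So
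$R_1<R_e$, $R_1\leq Cm^2$, and $y=\sqrt2\eta$ at $R_1$. In particular,
$\delta r^2\leq C\eps m^2$ on $(0,R_1]$.

\emph{Proof of \eqref{e:edge}.} At $R_1$, equations \eqref{e:ric} and
\eqref{e:yz} give
\[
 0\leq\partial_s(y^2-2\eta^2)
 =4\eta\Big(\eta-m^2+\delta r^2-\frac{1-3u}{1-u}\,\eta^2\Big).
\]
Since $\eta-\eta^2/3\leq3/4$, this implies $u(R_1)>1/4$. Also $-z=y^2/2$ at
$R_1$, so \eqref{e:K} becomes
\begin{equation}\label{e:K1}
 y(uR_1+1)\leq2m^2,\qquad\text{where } uR_1=R_1-y\geq y/3 .
\end{equation}
In particular $y\leq\frac32m^2$ at $R_1$.

Let $M=m^2-\delta R_1^2\geq(1-C\eps)m^2$. We claim that, with $y=y(R_1)$,
\begin{equation}\label{e:L}
 R_1\geq\min\{2M,\ 2M-y+y^2\}.
\end{equation}
Suppose that $R_1\leq2M$. Let $r_0$ be the last zero of $z$ before $R_1$; it
exists since $z(0+)=m^2$. On $(r_0,R_1)$ we have $2\rho'^2\leq(1-u)u'$, so
\[
 (V-\rho'^2)'\leq\Big(\frac{1-u}r-\frac M{r^2}\Big)u'
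 \leq\Big(\frac{1-u}{R_1}-\frac M{R_1^2}\Big)u' .
\]
The second inequality holds because, for fixed $u\in(0,1)$, the bracket
increases with $r$ on $(0,2M]$. Integrating, with $u_0=u(r_0)$ and
$u_1=u(R_1)$, we find
\[
 0<-u_1z(R_1)\leq(u_1-u_0)\Big[R_1\Big(1-\frac{u_0+u_1}2\Big)-M\Big]
 \leq u_1\Big[R_1\Big(1-\frac{u_1}2\Big)-M\Big].
\]
Thus $y^2/2\leq(R_1+y)/2-M$, which proves \eqref{e:L}.

If $y\leq1$, then \eqref{e:L} gives $R_1\geq2My$, and $1-u_1=y/R_1\leq1/(2M)$.
If $y>1$, then $R_1\geq2M$, and \eqref{e:K1} gives
$(y-1)(2M-y)\leq2(m^2-M)\leq C\eps m^2$. Since $y\leq\frac32m^2$, we conclude
that $y\leq1+C\eps$. In both cases \eqref{e:edge} follows.

\emph{The remaining bounds on $(0,R_1]$.} By \eqref{e:ric},
\[
 \dot\eta\geq m^2-\delta r^2-2\sqrt2\,r\eta-\eta^2 .
\]
As $r\leq Cm^2$, the right side is positive when $\eta$ is below an absolute
constant. Hence $\eta\geq c$.

Integrating \eqref{e:xi} from $r$ to $R$ and using $\eta<2m^2$ gives
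$\xi\leq2\delta+m^2(u(R)-u)/r^2$. So $uz\leq r^2\xi\leq m^2(1-u+C\eps)$, and
$z\leq\frac34m^2$ where $u\geq3/5$.

Finally, let $m\geq2$. At a first point where $z=-2m^2$, we would have
$\eta^2\geq-z\geq8$. Then \eqref{e:yz} and $\eta<2m^2$ would give
$\dot z\geq2\eta m^2(1-C\eps)-4m^2>0$, which is impossible at such a
point.\qed

\end{document}
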